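\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\Fl}{\mathrm{Fl}}

\title[Comparison theory and the Elliott invariant]{Comparison theory is independent of the Elliott invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no unital stably finite classifiable C$^*$-algebra is determined by its Elliott invariant, even among simple ASH algebras of stable rank one. For every such algebra $A$ and every $r\in(0,\infty]$ we construct a unital simple ASH algebra of stable rank one which has the Elliott invariant of $A$ and radius of comparison $r$. In particular there are continuum many Morita equivalence classes of simple nuclear monotracial C$^*$-algebras with the invariant of the Jiang--Su algebra, and likewise for the CAR algebra and for the C$^*$-algebra of any minimal diffeomorphism. It also follows that every unital stably finite classifiable C$^*$-algebra is the tensor product of two simple nuclear C$^*$-algebras without strict comparison. The main tool is a family of representations, indexed by a flag manifold, which preserves an obstruction to comparison although the obstruction is carried by a summand of arbitrarily small trace.
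\end{abstract}

\maketitle

\section{Introduction}

In a $\mathrm{II}_1$ factor the trace decides which projections are larger than which. Blackadar \cite{Bl} asked how much of this survives in a simple C$^*$-algebra, and proposed the property now called strict comparison of positive elements. Toms \cite{To4} established it for simple limits of recursive subhomogeneous algebras with slow dimension growth, and hence for the C$^*$-algebras of minimal diffeomorphisms. The recent solution of the Toms--Winter conjecture \cite{OA,EHSSTW,Th} shows that it is the exact boundary of the classification programme: a non-elementary simple separable nuclear C$^*$-algebra has strict comparison if and only if it absorbs the Jiang--Su algebra $\Z$.

We call a C$^*$-algebra \emph{finite classifiable} if it is unital, simple, separable, nuclear, stably finite and $\Z$-stable, and satisfies the UCT. Such algebras are determined by the Elliott invariant $\Ell$, which consists of ordered $\K$-theory, the class of the unit, the trace simplex, and the pairing of traces with $\K_0$ (see \cite{GLN,CGSTW}). The hypothesis of $\Z$-stability cannot be dropped altogether \cite{Ro1,To1,To2}. In \cite[Theorem 5.11]{To4} Toms found a continuum of simple nuclear algebras with a common Elliott invariant, distinguished by the radius of comparison $\rc$. He offered it as a counterpart to McDuff's family of $\mathrm{II}_1$ factors \cite{Mc}.

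Those counterexamples are built around special invariants. The families in \cite{To2,To4} are Villadsen algebras of the first type \cite{V1}, and they have very large trace simplices (see \cite{ELN}). This is forced by the construction: Niu \cite{Ni} proved that a simple AH algebra with diagonal maps and at most countably many extreme traces has strict comparison. Villadsen's algebras of the second type \cite{V2} have a unique trace, but their $\K_0$-groups are perforated, and the examples of \cite{To1} are detected by their stable rank. One could therefore still hope that some invariants force regularity. Is a simple nuclear C$^*$-algebra of stable rank one with the invariant of the CAR algebra isomorphic to the CAR algebra? Is $\Z$ recognised by its invariant? Our main result is that no finite classifiable algebra is recognised in this way.

\begin{thm}\label{main}
Let $A$ be a finite classifiable C$^*$-algebra and let $r\in(0,\infty]$. There is a unital simple separable approximately subhomogeneous (ASH) C$^*$-algebra $B_r$ of stable rank one such that
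\[
\Ell(B_r)\cong\Ell(A)\qquad\text{and}\qquad \rc(B_r)=r .
\]
\end{thm}

The algebras $B_r$ are nuclear and satisfy the UCT, so $B_r\otimes\Z\cong A$ by classification. Since $A$ itself has radius of comparison zero, every combination of a finite classifiable invariant with a radius in $[0,\infty]$ occurs. Thus no condition on $\K$-theory and traces that a finite classifiable algebra can satisfy will replace slow dimension growth in Toms's comparison theorem. As far as we know, the existence of even one such $B_r$ is new when $A$ is $\Z$ or a UHF algebra. We do not treat purely infinite or stably projectionless invariants.

Section \ref{apps} gives several consequences. Every finite classifiable invariant is shared by continuum many Morita equivalence classes of simple nuclear algebras. Taking $A=\Z$ gives a McDuff family whose members, like McDuff's factors, have a unique trace. No continuous homotopy invariant functor distinguishes $B_r$ from $A$; Toms obtained this for one particular $A$ in \cite{To2}. The algebras $B_r$ have real rank one even when $A$ is AF. Finally, $A$ factors as a tensor product of two simple nuclear algebras, neither of which is $\Z$-stable, and $\Z$ has continuum many tensor square roots.

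Let us describe the method. We write $A$ as a limit of low-dimensional subhomogeneous algebras and attach to each a contractible complex of large dimension. This does not affect $\K$-theory. To leave the traces unchanged as well, we arrange that each attached complex has almost no weight in the following stage. In a Villadsen algebra of the first type such a loss of weight destroys the obstruction to comparison. Here the few summands which see the old complex are placed on mutually orthogonal lines, each with its own independent parameter, and the lines move freely through the whole multiplicity space. A computation on the flag manifold (Lemma \ref{flag}) shows that the obstruction is then multiplied by the full multiplicity, although only a small fraction of that multiplicity is occupied.

Chern class obstructions and twisted multiplicity bundles are due to Villadsen \cite{V1,V2}. Hiding such obstructions inside a contractible space is an idea of Toms \cite{To2}, who has also recently used Schubert calculus in the study of uniform property $\Gamma$ \cite{To6}. Our proof of stable rank one uses the nilpotent perturbation argument familiar from \cite{V1,EHT}. The upper bound for $\rc(B_r)$ comes from \cite{To4}.

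Section \ref{prelim} fixes notation and prepares the building blocks for $A$. Section \ref{flags} contains the cohomological computation. In Section \ref{constr} we construct $B_r$ and prove Theorem \ref{main}, and Section \ref{apps} is devoted to applications.

\section{Preliminaries}\label{prelim}

\subsection{The radius of comparison}
For positive $a,b\in\M_\infty(D)$ we write $a\precsim b$ if $v_nbv_n^*\to a$ for some sequence $(v_n)$. We let $1_T$ denote the unit of $\M_T(D)$ and $\T(D)$ the set of tracial states. For $\tau\in\T(D)$ put $d_\tau(a)=\lim_n\tau(a^{1/n})$. All of our algebras are nuclear, so their quasitraces are traces. The \emph{radius of comparison} \cite{To3} of a unital stably finite $D$ is the infimum of those $r\geq0$ for which
\[
\big(\,d_\tau(a)+r<d_\tau(b)\ \text{ for all }\tau\in\T(D)\,\big)\ \Longrightarrow\ a\precsim b .
\]
It is $\infty$ if there is no such $r$.

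A \emph{recursive subhomogeneous} (RSH) algebra \cite{Ph} is built in finitely many steps. At step $k$ one forms the pullback of the algebra constructed so far and $C(X_k,\M_{n(k)})$, along a unital homomorphism to $C(X_k^{(0)},\M_{n(k)})$, where $X_k^{(0)}\subseteq X_k$ is closed. Each irreducible representation is equivalent to the evaluation $\ev_x$ at a point of some base space $X_k$.

\begin{thm}\label{upper}
\begin{enumerate}
\item[(i)] \textup{(\cite[Theorem 5.1]{To4})} A separable RSH algebra $D$ satisfies
$\rc(D)\leq\max_k \dim(X_k)/(2n(k))$.
\item[(ii)] \textup{(\cite[Propositions 3.2.3 and 3.2.4]{BRTTW})} If $D$ is a simple unital limit of separable RSH algebras $D_j$, then $\rc(D)\leq\liminf_j\rc(D_j)$.
\end{enumerate}
\end{thm}

\subsection{Models for classifiable algebras}
Call an RSH algebra \emph{cellular} if every $X_k$ is a closed disc and $X_k^{(0)}$ is its boundary. A tensor product of two cellular algebras is cellular: its discs are the products of the discs of the factors, and matrix sizes multiply.

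\begin{prop}\label{model}
A finite classifiable algebra $A$ is the closure of the union of a sequence $A_1\subseteq A_2\subseteq\cdots$ of unital cellular subalgebras with the following properties.
\begin{enumerate}
\item[(i)] All discs have dimension at most $4$, and the least dimension of an irreducible representation of $A_i$ tends to infinity.
\item[(ii)] For all $i$ and $\epsilon>0$ there is an ideal $K\cong C_0(\R^e,\M_D)$ of $A_i$, with $e\geq1$, such that $\|\tau|_K\|<\epsilon$ for every $\tau\in\T(A)$.
\item[(iii)] Given $c,\epsilon>0$, for all large $i$ there is $b\in\M_\infty(A_i)_+$ such that $c-\epsilon\leq d_\sigma(b)\leq c$ for every $\sigma\in\T(A_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use Elliott's range theorem \cite{El} in the form \cite[Theorem 13.50]{GLN}; see also \cite{Li}. Together with classification, it presents $A$ as the limit of a system $(A_i^0)$ with unital injective maps. Each $A_i^0$ is obtained from a homogeneous algebra over a finite complex of dimension at most $3$, together with some matrix algebras, by attaching matrix algebras over intervals. Such an algebra is cellular. Write $\Z$ as the closure of an increasing union of dimension drop algebras
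\[
Z_i=\{f\in C([0,1],\M_{p_i}\otimes\M_{q_i}) : f(0)\in\M_{p_i}\otimes1,\ f(1)\in1\otimes\M_{q_i}\}
\]
with $p_i,q_i\to\infty$ \cite{JS}. Put $A_i=A_i^0\otimes Z_i\subseteq A\otimes\Z\cong A$. Then (i) holds.

Every trace on $A\otimes\Z$ restricts to the unique trace on $\Z$. Choose an open interval $I\subseteq(0,1)$ such that this trace has norm less than $\epsilon$ on the ideal $C_0(I,\M_{p_iq_i})$ of $Z_i$. The tensor product of this ideal with the ideal given by the interior of the last disc of $A_i^0$ satisfies (ii).

For (iii), choose projections over $\M_{p_i}\otimes1$ and $1\otimes\M_{q_i}$ whose normalised traces lie in $[c-\epsilon,c]$. Call them $P$ and $Q$, and suppose for instance that $P$ has the smaller rank. There are paths of projections $P_t\leq Q_t$ with $P_0=P$ and $Q_1=Q$. Take $b(t)=P_t+t(Q_t-P_t)$, an element of $\M_\infty(Z_i)$.
\end{proof}

We fix $A$ and $(A_i)$ until the end of Section \ref{constr}. Recall that $A$ has stable rank one \cite{Ro2}.

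\subsection{Preparatory results}
By a \emph{representation} we shall mean a unital $*$-homomorphism into a matrix algebra. Two representations are \emph{homotopic} if they are joined by a pointwise continuous path of representations. Unitarily equivalent representations are homotopic, and so are evaluations at two points of the same disc. We write $N\pi$ for the direct sum of $N$ copies of $\pi$.

\begin{lem}\label{contain}
Let $\pi$ be a representation of $A_i$. For all large $i'$, the restriction to $A_i$ of any irreducible representation of $A_{i'}$ is homotopic to a representation which contains $\pi$.
\end{lem}

\begin{proof}
Let $\rho$ be an irreducible constituent of $\pi$. Let $\Omega$ be the disjoint union of those discs of $A_i$ on which no evaluation contains $\rho$, and put $J=\bigcap_{x\in\Omega}\ker\ev_x$. Since $\Omega$ is compact, every irreducible representation of $A_i/J$ is contained in some $\ev_x$ with $x\in\Omega$. Hence $\rho(J)\neq0$. An irreducible representation which does not vanish on $J$ is an evaluation on one of the remaining discs, so it is homotopic to a representation containing $\rho$.

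Fix a nonzero $a\in J_+$. As $A$ is simple, $1=\sum_{l=1}^M x_l^*ax_l$ with the $x_l$ in some $A_{i_0}$. For $i'\geq i_0$, every representation $\eta$ of $A_{i'}$ thus satisfies $\mathrm{rank}\,\eta(a)\geq\dim(\eta)/M$. The irreducible representations of $A_i$ have bounded dimension. By Proposition \ref{model}(i), the number of constituents of $\eta|_{A_i}$ that do not vanish on $J$ therefore tends to infinity with $i'$, uniformly in $\eta$. For large $i'$ we may assign to the constituents $\rho$ of $\pi$ distinct constituents of $\eta|_{A_i}$ of this kind.
\end{proof}

The irreducible representations of $A_i$ fall into finitely many homotopy classes. For a representation $\pi$ of $A_i$, let $v(\pi)$ be the probability vector which records, for each class, the fraction of $\dim\pi$ taken up by irreducible constituents in that class. Choose a representation $\eta_n$ of $A_n$ for each $n$. After passing to a subsequence of the $\eta_n$, we may assume that for every $i$ the limit
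\[
w^i=\lim_n v(\eta_n|_{A_i})
\]
exists. Say that a representation $\pi$ of $A_i$ is \emph{$\delta$-balanced} if $v(\pi)\leq(1+\delta)w^i$ in every coordinate.

\begin{lem}\label{balance}
For all $i$ and $\delta>0$, the algebra $A_i$ has $\delta$-balanced representations of arbitrarily large dimension. Let $\pi$ be one of them, of dimension $d$, with $\delta<1/2$. Let $i'>i$ and $\delta'>0$. Then $A_{i'}$ has $\delta'$-balanced representations $\pi'$, of arbitrarily large dimension $d'$, with the following property. For every integer $0\leq N\leq(1-2\delta)d'/d$, the restriction $\pi'|_{A_i}$ is homotopic to $N\pi\oplus\omega$ for some $\omega$.
\end{lem}

\begin{proof}
Delete from $\eta_n|_{A_{i'}}$ all constituents in classes where $w^{i'}$ vanishes, and call the result $\pi'_n$. The fraction of the dimension that was deleted tends to zero. So $v(\pi'_n)\to w^{i'}$ and $v(\pi'_n|_{A_i})\to w^i$. For large $n$, the representation $\pi'_n$ is $\delta'$-balanced and $v(\pi'_n|_{A_i})\geq(1-\delta)w^i$. Both properties pass to multiples of $\pi_n'$. The same argument at level $i$ proves the first assertion. If $\pi'$ is such a multiple and $N$ is as stated, then
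\[
Nd\,v(\pi)\leq(1-2\delta)(1+\delta)d'w^i\leq d'\,v(\pi'|_{A_i}).
\]
Thus $\pi'|_{A_i}$ has at least as many constituents as $N\pi$ in each homotopy class.
\end{proof}

\section{A non-embedding result over flag manifolds}\label{flags}

Cohomology in this section has rational coefficients.

\begin{dfn}
A line bundle $L$ over a finite complex has \emph{width at least $R$} if $c_1(L)^{R-1}\neq0$.
\end{dfn}

If $L$ embeds in a trivial bundle of rank $T$, then $c(L)^{-1}$ is the total Chern class of a bundle of rank $T-1$, so $c_1(L)^T=0$. Hence a line bundle of width at least $R$ embeds in no trivial bundle of rank less than $R$. The tautological bundle over $\C P^{R-1}$ has width at least $R$.

Let $\Fl(k,n)$ be the manifold of $k$-tuples $(E_1,\ldots,E_k)$ of mutually orthogonal lines in $\C^n$. Its real dimension is $2kn-k(k+1)$. We also write $E_i$ for the corresponding line bundles. The goal of this section is the following lemma. Note that the rank of $V$ in it does not depend on $n$.

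\begin{lem}\label{flag}
Let $L$ be a line bundle of width at least $R$ over a finite complex $Y$. Let $R\leq k\leq n$ and $m\geq1$. Over $Y^R\times\Fl(k,n)$ form the bundle
\[
V_0=\bigoplus_{i=1}^R L_i\otimes E_i,
\]
where $L_i$ is the pullback of $L$ from the $i$-th copy of $Y$. Let $V$ be the external direct sum of $m$ copies of $V_0$, a bundle over $(Y^R\times\Fl(k,n))^m$. Then the tautological line bundle over the projective bundle $\mathbb{P}(V)$ has width at least $mnR$.
\end{lem}

\begin{proof}
For a bundle $W$ let $s_N(W)$ be the component of $c(W)^{-1}$ in $H^{2N}$.

\textbf{Step 1.} We show that $s_{R(n-1)}(V_0)\neq0$. The projection $\Fl(k,n)\to\Fl(R,n)$ is a tower of projective bundles, hence injective on cohomology. So we may assume that $k=R$. With $\lambda_i=c_1(L_i)$ and $u_i=c_1(E_i)$ we have
\[
c(V_0)^{-1}=\prod_{i=1}^R(1+u_i+\lambda_i)^{-1}
=\sum_{j_1,\ldots,j_R\geq0}\ \prod_{i=1}^R(-\lambda_i)^{j_i}(1+u_i)^{-j_i-1}.
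\]
Distinct tuples $(j_i)$ contribute to distinct K\"unneth components. Consider $j_i=i-1$, for which $\prod_i\lambda_i^{j_i}\neq0$. The sum of these $j_i$ and half the dimension of $\Fl(R,n)$ is $R(n-1)$. It therefore suffices to prove that
\begin{equation}\label{integral}
\int_{\Fl(R,n)}\ \prod_{i=1}^R(1+u_i)^{-i}\neq0 .
\end{equation}

Over $(\C P^{n-1})^R$, the orthogonal projections $E_i\to E_j$ define a section of the bundle $\bigoplus_{i<j}\mathrm{Hom}(E_i,E_j)$. Its zero set is $\Fl(R,n)$. It is transverse to zero, because at an orthogonal tuple, tilting $E_i$ towards $E_j$ changes the $(i,j)$ component and no other. So $\Fl(R,n)$ is Poincar\'e dual to
\[
\pm\prod_{i<j}(u_j-u_i)=\pm\det\big(u_i^{\,b-1}\big)_{i,b=1}^R .
\]
Up to sign, the integral in (\ref{integral}) is the coefficient of $(u_1\cdots u_R)^{n-1}$ in the product of this determinant with the integrand. The coefficient of $u^{n-b}$ in $(1+u)^{-i}$ is $(-1)^{n-b}\binom{n-b+i-1}{i-1}$. Thus the integral equals
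\[
\pm\det\left(\binom{n-b+i-1}{i-1}\right)_{i,b=1}^R .
\]
Row $i$ lists the values at $b=1,\ldots,R$ of a polynomial of degree exactly $i-1$. The determinant is therefore a nonzero multiple of a Vandermonde determinant, and (\ref{integral}) follows.

\textbf{Step 2.} By the K\"unneth formula and Step 1, $s_{mR(n-1)}(V)\neq0$. The rank of $V$ is $mR$. If $x$ is the first Chern class of the tautological line bundle, then integration along the fibres of $\mathbb{P}(V)$ sends $x^{mR-1+N}$ to $\pm s_N(V)$. Taking $N=mR(n-1)$ gives $x^{mnR-1}\neq0$.
\end{proof}

\section{The construction}\label{constr}

\subsection{Attaching a contractible complex}
Let $\pi:A_i\to\M_d$ be a representation, and let $X$ be a finite contractible CW complex with a distinguished vertex $x_0$. Put
\[
A_i[\pi,X]=\{(a,f)\in A_i\oplus C(X,\M_d) : f(x_0)=\pi(a)\}.
\]
This is a cellular algebra; call it $B$. For $b=(a,f)\in B$ we write $b(x)=\ev_x(b)=f(x)$ and $q(b)=a$. Let $\iota:A_i\to B$ send $a$ to $(a,\pi(a))$, where $\pi(a)$ is viewed as a constant function. Then $q\iota=\mathrm{id}$, and $\iota q$ is homotopic to the identity because $X$ deformation retracts to $x_0$.

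The irreducible representations of $B$ are those which factor through $q$ and the $\ev_x$ with $x\neq x_0$. The \emph{weight} of $\tau\in\T(B)$ is the norm of its restriction to $\ker q$. The weight of a representation is that of its normalised trace. It is the fraction of the dimension taken up by evaluations on $X\setminus\{x_0\}$. Since $b-\iota q(b)\in\ker q$ for every $b$,
\begin{equation}\label{weight}
\|\tau-\tau\iota q\|\leq2\,\mathrm{weight}(\tau).
\end{equation}

We first return the attached complex to the original sequence, at a small cost in trace.

\begin{lem}\label{return}
Let $B=A_i[\pi,X]$, let $\F\subseteq B$ be finite, and let $\delta>0$. There are $i'>i$ and a unital injective homomorphism $\beta:B\to A_{i'}$ with the following properties.
\begin{enumerate}
\item[(i)] The map $\beta$ is homotopic to $q:B\to A_i\subseteq A_{i'}$ through unital homomorphisms $\beta_t$ such that $\|\sigma\beta_t-\sigma q\|\leq\delta$ for all $\sigma\in\T(A_{i'})$.
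\item[(ii)] For each $b\in\F$, the element $\beta(b)$ is within $\delta$ of an invertible element of $A_{i'}$.
\item[(iii)] For each nonzero $b\in\F$, the element $\beta\big((b^*b-\|b\|^2/2)_+\big)$ is full in $A_{i'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $l>i$ for which the conclusion of Lemma \ref{contain} holds. Choose an ideal $K\cong C_0(\R^e,\M_D)$ of $A_l$ as in Proposition \ref{model}(ii), with $\epsilon=\delta/2$. Evaluation at $u\in\R^e$ extends to an irreducible representation of $A_l$. Let $\gamma_u:B\to\M_D$ be its composition with $q$.

By the choice of $l$, the representation $\gamma_0$ is homotopic to $(\pi\oplus\omega)q=\ev_{x_0}\oplus\omega q$ for some $\omega$. Continue this homotopy by moving $x_0$ along a path which covers all of $X$. We obtain a path $(\lambda_s)_{s\in[0,1]}$ of representations of $B$ with $\lambda_0=\gamma_0$, such that each $\ev_x$ is contained in some $\lambda_s$. Set
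\[
\gamma'_u=\begin{cases}
\lambda_{1-2|u|}, & |u|\leq1/2,\\
\gamma_{(2|u|-1)u/|u|}, & 1/2\leq|u|\leq1,\\
\gamma_u, & |u|\geq1 .
\end{cases}
\]
For $b\in B$, the function $u\mapsto\gamma'_u(b)-\gamma_u(b)$ is an element of $K$. Let $\beta(b)$ be the sum of this element and $q(b)$. The algebra $A_l$ embeds in the direct sum of $A_l/K$ and the multiplier algebra of $K$. In each summand $\beta$ is a unital homomorphism, so it is one into $A_l$. The family $(\gamma'_u)$ includes every $\gamma_u$ and every $\lambda_s$. Hence $\beta(b)=0$ implies that $q(b)=0$ and that $b(x)=0$ for all $x$. So $\beta$ is injective.

Shrinking the path $\lambda$ to $\lambda_0$, and then undoing the radial collapse, gives a homotopy $\beta_t$ from $\beta$ to $q$. Throughout it, $\beta_t(b)-q(b)$ is an element of $K$ supported in the unit ball. Let $h\in K$ be a scalar-valued positive contraction which equals $1$ on that ball. Then
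\[
|\sigma(\beta_t(b)-q(b))|\leq2\|b\|\,\sigma(h),\qquad\sigma\in\T(A_l).
\]
We have $\tau(h)<\delta/2$ for all $\tau\in\T(A)$. By compactness, the same inequality holds for all traces on $A_{i'}$ once $i'$ is large. This gives (i). Properties (ii) and (iii) hold for large $i'$ because $A$ has stable rank one and is simple.
\end{proof}

Next we define the family of representations which will carry the obstruction. Let $B=A_i[\pi,X]$ with $\dim\pi=d$, and let $1\leq k\leq n$. Let $Z$ be obtained from $X^k\times\Fl(k,n)$ by collapsing $\{x_0\}^k\times\Fl(k,n)$ to a point $*$. It is a finite CW complex. A deformation retraction of $X$ to $x_0$ contracts $Z$ to $*$, and
\begin{equation}\label{dimZ}
\dim Z\leq k(\dim X+2n).
\end{equation}
For $z=(x_1,\ldots,x_k,E_1,\ldots,E_k)$, let $P_i$ be the projection onto $E_i$ and put $P_0=1-\sum_{i\geq1}P_i$. Define $\psi_z:B\to\M_d\otimes\M_n$ by
\begin{equation}\label{block}
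\psi_z(b)=b(x_0)\otimes P_0+\sum_{i=1}^k b(x_i)\otimes P_i .
\end{equation}
If all $x_i$ equal $x_0$, this is $b(x_0)\otimes1$ whatever the lines may be. So $z\mapsto\psi_z$ is continuous on $Z$, and $\psi_*=n\,\pi q$. Every $\psi_z$ has weight at most $k/n$.

\subsection{The inductive system}\label{system}
Fix $r\in(0,\infty]$. Let $r_j=r$ if $r$ is finite, and $r_j=j$ otherwise. Put $\delta_j=2^{-j-3}$. We shall construct algebras $B_j=A_{i_j}[\pi_j,X_j]$, finite sets $\F_j\subseteq B_j$, and unital homomorphisms $\phi_j:B_j\to B_{j+1}$. Write $q_j$ and $\iota_j$ for the maps associated with $B_j$, and set
\[
d_j=\dim\pi_j,\qquad k_j=\lfloor r_jd_j\rfloor .
\]
The representation $\pi_j$ will be $\delta_j$-balanced, and $d_j$ will be so large that $d_j\geq j$ and $k_j\geq1$. The complex $X_j$ will contain, as a wedge summand, the cone $C_j$ over $\C P^{k_j-1}$ with vertex $x_0$.

Start with $i_1=1$, a suitable $\pi_1$ from Lemma \ref{balance}, and $X_1=C_1$. Whenever $B_j$ has been constructed, choose a dense sequence in it. Let $\F_j$ consist of the images of the first $j$ terms of the sequences chosen in $B_1,\ldots,B_j$. Then $\phi_j(\F_j)\subseteq\F_{j+1}$, and the images of the $\F_j$ will have dense union in the limit.

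Suppose that $B_j$ has been constructed. We make four choices.

\smallskip\noindent
\textbf{Step 1.} Apply Lemma \ref{return} to $B_j$, $\F_j$ and $\delta_j$. This gives $i_{j+1}$ and $\beta_j:B_j\to A_{i_{j+1}}$.

\smallskip\noindent
\textbf{Step 2.} Choose $n_j$ with
\begin{equation}\label{nchoice}
k_j/n_j\leq\delta_j/2,\qquad \dim X_j\leq2\delta_jn_j .
\end{equation}
Form the complex $Z$ and the representations $\psi_z$ of $B_j$, with $k=k_j$ and $n=n_j$. For each $b\in\F_j$ choose a point $x_b\in X_j$. If $b(x)$ is singular for some $x\in X_j$, we require that $b(x_b)$ be singular.

\smallskip\noindent
\textbf{Step 3.} Apply Lemma \ref{balance} to $\pi_j$, obtaining a $\delta_{j+1}$-balanced representation $\pi_{j+1}$ of $A_{i_{j+1}}$. Put
\[
m_j=\left\lfloor\frac{(1-2\delta_j)d_{j+1}}{n_jd_j}\right\rfloor-|\F_j|d_j .
\]
By taking $d_{j+1}$ large we ensure that $m_j\geq1$ and
\begin{equation}\label{mchoice}
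|\F_j|d_j/m_j\leq\delta_j/2,\qquad (1-3\delta_j)d_{j+1}\leq m_jn_jd_j\leq d_{j+1}.
\end{equation}
The restriction of $\pi_{j+1}$ to $A_{i_j}$ is homotopic to $N\pi_j\oplus\omega$, where $N=m_jn_j+|\F_j|n_jd_j$. Define a representation of $B_j$ by
\[
\kappa=\omega q_j\oplus\bigoplus_{b\in\F_j}(n_jd_j)\,\ev_{x_b}.
\]

\smallskip\noindent
\textbf{Step 4.} Let $X_{j+1}$ be the interval $[0,1]$, with the vertex of $C_{j+1}$ glued to $0$ and the point $(*,\ldots,*)$ of $Z^{m_j}$ glued to $1$. Its base point is $x_0=0$. This is a finite contractible complex, and it determines $B_{j+1}$. We define $\phi_j$ by requiring that $q_{j+1}\phi_j=\beta_j$ and by specifying $\ev_x\phi_j$ for each $x\in X_{j+1}$.
\begin{itemize}
\item On $C_{j+1}$ it is constant, equal to $\pi_{j+1}\beta_j$.
\item At $(z_1,\ldots,z_{m_j})\in Z^{m_j}$ it is
\begin{equation}\label{big}
\psi_{z_1}\oplus\cdots\oplus\psi_{z_{m_j}}\oplus\kappa .
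\end{equation}
\item On $[0,1]$ it runs through three homotopies. The first leads from $\pi_{j+1}\beta_j$ to $\pi_{j+1}q_j$ and is given by Lemma \ref{return}(i). The second leads on to $(N\pi_j\oplus\omega)q_j$ through representations which factor through $q_j$. The third moves $|\F_j|n_jd_j$ of the summands $\pi_jq_j=\ev_{x_0}$ along paths in $X_j$ to the points $x_b$. It ends at the value of (\ref{big}) at $(*,\ldots,*)$.
\end{itemize}
This completes the induction. The maps $\phi_j$ are injective because the $\beta_j$ are. Put
\[
B_r=\lim_{\longrightarrow}(B_j,\phi_j),
\]
a unital separable ASH algebra. (The subscript $r$ will always refer to this limit, and the subscripts $j,l$ to its stages.) We write $\phi_{j,l}:B_j\to B_l$ for the composite maps.

We record three estimates. First,
\begin{equation}\label{small}
\mathrm{weight}(\tau\phi_j)\leq\delta_j\qquad\text{for all }\tau\in\T(B_{j+1}).
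\end{equation}
The traces which satisfy this inequality form a closed convex set, so it is enough to check it on irreducible representations. Lemma \ref{return}(i) gives it for those which factor through $q_{j+1}$, on $C_{j+1}$, and along the first homotopy. Along the second homotopy the weight is zero. Elsewhere it is at most $k_j/n_j+|\F_j|d_j/m_j\leq\delta_j$.

Second, the integer $m_jn_jk_j$ is at most $r_jm_jn_jd_j\leq r_{j+1}d_{j+1}$. Hence
\begin{equation}\label{kgrow}
m_jn_jk_j\leq k_{j+1}.
\end{equation}
Third, (\ref{dimZ}), (\ref{nchoice}) and (\ref{kgrow}) give
\begin{equation}\label{dimX}
\dim X_{j+1}\leq2(1+\delta_j)k_{j+1}.
\end{equation}

\subsection{The Elliott invariant}

\begin{prop}\label{ell}
$\Ell(B_r)\cong\Ell(A)$.
\end{prop}

\begin{proof}
The $q_j$ are unital homotopy equivalences, and $q_{j+1}\phi_j=\beta_j$ is homotopic to $q_j$. They therefore induce isomorphisms $\K_*(B_r)\cong\K_*(A)$ which preserve the class of the unit and the positive cone.

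For $\tau\in\T(B_r)$ write $\tau_l$ for its restriction to $B_l$. For $\sigma\in\T(A)$ write $\sigma_l$ for its restriction to $A_{i_l}$. By (\ref{weight}) and (\ref{small}),
\begin{equation}\label{close}
\|\tau_l-\tau_l\iota_lq_l\|\leq2\delta_l .
\end{equation}
We have $\tau_l\iota_l=\tau_{l+1}\phi_l\iota_l$. Combining (\ref{close}) at stage $l+1$ with Lemma \ref{return}(i), we find
\[
\big\|\tau_l\iota_l-(\tau_{l+1}\iota_{l+1})|_{A_{i_l}}\big\|\leq2\delta_{l+1}+\delta_l .
\]
Lemma \ref{return}(i) also gives $\|\sigma_{l+1}q_{l+1}\phi_l-\sigma_lq_l\|\leq\delta_l$. The errors are summable. So the formulas
\[
\Theta(\tau)|_{A_{i_j}}=\lim_l\,(\tau_l\iota_l)|_{A_{i_j}},\qquad
\Xi(\sigma)|_{B_j}=\lim_l\,\sigma_lq_l\phi_{j,l}
\]
converge in norm, uniformly in $\tau$ and $\sigma$. They define continuous affine maps $\Theta:\T(B_r)\to\T(A)$ and $\Xi:\T(A)\to\T(B_r)$. Moreover,
\[
\|\Theta(\tau)_l-\tau_l\iota_l\|\to0\qquad\text{and}\qquad\|\Xi(\sigma)_l-\sigma_lq_l\|\to0 .
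\]
By (\ref{close}) and the identity $q_l\iota_l=\mathrm{id}$, the maps $\Theta$ and $\Xi$ are mutually inverse.

Finally, $q_l\phi_{j,l}$ is homotopic to $q_j$. For a projection $p$ over $B_j$ this gives $\sigma(q_l\phi_{j,l}(p))=\sigma(q_j(p))$ for all $l\geq j$. Thus $\Xi(\sigma)(p)=\sigma(q_j(p))$, and the pairings agree.
\end{proof}

\subsection{Simplicity and stable rank}

\begin{prop}\label{simple}
$B_r$ is simple and has stable rank one.
\end{prop}

\begin{proof}
Let $J$ be a nonzero closed ideal. Choose $b\in\F_j$, for some $j$, within $1/10$ of an element of $J$ of norm one. The image of $b$ in $B_r/J$ has norm at most $1/10$, so $c=(b^*b-\|b\|^2/2)_+$ belongs to $J$. By Lemma \ref{return}(iii), no irreducible representation of $B_{j+1}$ which factors through $q_{j+1}$ annihilates $\phi_j(c)$. Let $\rho$ be an irreducible representation of $B_{j+2}$. By (\ref{small}), $\rho\phi_{j+1}$ has weight less than one, so it has a constituent which factors through $q_{j+1}$. Hence $\rho(\phi_{j,j+2}(c))\neq0$. It follows that $\phi_{j,j+2}(c)$ is full, and $J=B_r$.

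For the stable rank, it suffices to show that $\phi_j(b)$ is within $2\delta_j$ of an invertible element whenever $b\in\F_j$. Let $F:X_{j+1}\to\M_{d_{j+1}}$ be the function $x\mapsto\phi_j(b)(x)$. By Lemma \ref{return}(ii) there is an invertible $g\in A_{i_{j+1}}$ within $\delta_j$ of $\beta_j(b)$. We must extend $\pi_{j+1}(g)$ to an invertible function on $X_{j+1}$ which is close to $F$. On $C_{j+1}$ we take the constant extension.

On $Z^{m_j}$ we have $F=F_1\oplus\cdots\oplus F_{m_j}\oplus\kappa(b)$. Here each $F_l$ has size $n_jd_j$, and $\kappa(b)$ is a constant matrix. We claim that this function is a limit of invertible ones. If $b(x)$ is invertible for all $x\in X_j$, then every $F_l$ is invertible by (\ref{block}), and we need only perturb $\kappa(b)$. Otherwise $\kappa(b)$ contains $n_jd_j$ copies of the singular matrix $b(x_b)$. After multiplication by constant unitaries on both sides, $F$ then takes the form
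\[
\big(F_1\oplus\cdots\oplus F_{m_j}\oplus0_{n_jd_j}\big)\oplus c'
\]
with $c'$ constant. The expression in parentheses becomes nilpotent when it is multiplied by a cyclic permutation of its $m_j+1$ blocks. So it is a limit of invertibles, as is $c'$. This proves the claim. Choose an invertible function on $Z^{m_j}$ within $\delta_j$ of $F$.

It remains to treat $[0,1]$. Invertible values have been prescribed at both endpoints, and each is within $\delta_j$ of the value of $F$. Interpolating the two errors linearly gives a path within $\delta_j$ of $F$ with the prescribed endpoints. The singular matrices form an algebraic set of real codimension two. An arbitrarily small perturbation, fixed at the endpoints, therefore makes this path invertible.
\end{proof}

\subsection{The radius of comparison}

\begin{prop}\label{radius}
$\rc(B_r)=r$.
\end{prop}

\begin{proof}
By Theorem \ref{upper}, Proposition \ref{model}(i) and (\ref{dimX}),
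\[
\rc(B_r)\leq\liminf_j\,(1+\delta_{j-1})\frac{k_j}{d_j}=r .
\]

For the reverse inequality, let $0<c<r$ and $\epsilon>0$. Choose $j$ so large that $1/d_j<\epsilon$, that
\begin{equation}\label{room}
\frac{k_j}{d_j}\prod_{l\geq j}(1-3\delta_l)>c,
\end{equation}
and that Proposition \ref{model}(iii) applies to $A_{i_j}$. Let $b\in\M_\infty(B_j)_+$ be the image under $\iota_j$ of the element it provides. Then $c-\epsilon\leq d_\tau(b)\leq c$ for all $\tau\in\T(B_j)$. In particular,
\begin{equation}\label{rankb}
\mathrm{rank}\,\rho(b)\leq c\dim\rho\qquad\text{for every representation $\rho$ of $B_j$.}
\end{equation}

Let $p:\C P^{k_j-1}\to\M_{k_j}$ be the tautological projection, and let $e\in\M_{d_j}$ be a projection of rank one. Give $C_j$ the coordinates $(t,y)\in[0,1]\times\C P^{k_j-1}$, with $t=0$ at the vertex. Define $a\in\M_{k_j}(\ker q_j)$ by $a(t,y)=t\,p(y)\otimes e$ on $C_j$, and by $a=0$ on the rest of $X_j$. Then $d_\tau(a)\leq1/d_j<\epsilon$, so
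\[
d_\tau(a)+c-2\epsilon<d_\tau(b),\qquad\tau\in\T(B_r).
\]
We shall prove that $a\not\precsim b$ in $B_r$. This gives $\rc(B_r)\geq c-2\epsilon$, and the proposition follows.

For $l\geq j$ put $a_l=\phi_{j,l}(a)$ and $b_l=\phi_{j,l}(b)$, regarded as functions on $X_l$. Put also
\[
R_l=k_j\prod_{h=j}^{l-1}m_hn_h,\qquad T_l=\lfloor cd_l\rfloor .
\]
By (\ref{kgrow}) we have $R_l\leq k_l$. By (\ref{mchoice}) and (\ref{room}) we have $T_l<R_l$.

\smallskip\noindent
\textbf{Claim.} For each $l\geq j$ there are a finite complex $Y_l$, a continuous map $f_l:Y_l\to X_l$, and a rank one projection $p_l$ over $C(Y_l)$, such that
\begin{enumerate}
\item[(a)] the range of $p_l$ is a line bundle of width at least $R_l$;
\item[(b)] $(a_l\circ f_l)\,p_l=p_l$;
\item[(c)] $b_l\circ f_l\precsim1_{T_l}$ over $C(Y_l)$.
\end{enumerate}

\smallskip\noindent
\emph{Proof of the claim.} For $l=j$, take for $Y_j$ the base of the cone $C_j$, and let $p_j=p\otimes e$. Condition (c) holds by (\ref{rankb}), since $b$ is constant on $X_j$.

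Suppose that the claim holds for $l$. Write $R,k,m,n$ for $R_l,k_l,m_l,n_l$, and let $L$ be the range of $p_l$. Map $Y_l^R\times\Fl(k,n)$ to the complex $Z$ used at stage $l$ by
\[
(y_1,\ldots,y_R,E)\longmapsto z=\big(f_l(y_1),\ldots,f_l(y_R),x_0,\ldots,x_0,E\big).
\]
By (\ref{block}) and (b), the operator $\psi_z(a_l)$ acts as the identity on $\bigoplus_{i\leq R}L_{y_i}\otimes E_i$. This space is the fibre of the bundle $V_0$ of Lemma \ref{flag}. By (\ref{rankb}) we have $\mathrm{rank}\,b_l(x_0)\leq T_l$. Together with (c) this gives, over $Y_l^R\times\Fl(k,n)$,
\[
\psi_z(b_l)\ \precsim\ \sum_{i=0}^k1_{T_l}\otimes P_i\ =\ 1_{nT_l}.
\]

Now take the product of $m$ copies of this map, which has values in $Z^m\subseteq X_{l+1}$. By (\ref{big}), the pullback of $a_{l+1}$ acts as the identity on a copy of the bundle $V$ of Lemma \ref{flag}. The pullback of $b_{l+1}$ is Cuntz below a constant projection of rank
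\[
mnT_l+\mathrm{rank}\,\kappa(b_l)\leq c\,(mnd_l+\dim\kappa)=cd_{l+1},
\]
and hence below $1_{T_{l+1}}$. Let $Y_{l+1}=\mathbb{P}(V)$, let $f_{l+1}$ be its projection to the base followed by the map into $Z^m$, and let $p_{l+1}$ project onto the tautological line in $V$. Then (b) and (c) hold, and Lemma \ref{flag} gives (a). The claim is proved.

\smallskip
If $a\precsim b$ in $B_r$, then $\|vb_lv^*-a_l\|<1$ for some $l\geq j$ and some $v\in\M_\infty(B_l)$. Pull this inequality back to $Y_l$ and compress by $p_l$. By (b) and (c) we obtain $p_l\precsim b_l\circ f_l\precsim1_{T_l}$. So a line bundle of width at least $R_l$ embeds in a trivial bundle of rank $T_l<R_l$, which is impossible.
\end{proof}

Propositions \ref{ell}, \ref{simple} and \ref{radius} together prove Theorem \ref{main}.

\section{Applications}\label{apps}

We now write $B_r(A)$ for an algebra obtained from $A$ and $r$ by the construction of Section \ref{constr}.

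\subsection{McDuff families}

\begin{cor}
For every finite classifiable $A$, the algebras $B_r(A)$ with $0<r<\infty$ lie in continuum many Morita equivalence classes. The algebras $B_r(\Z)$ are pairwise Morita inequivalent. Each has a unique trace, no projections other than $0$ and $1$, and the $\K$-theory of $\C$.
\end{cor}

\begin{proof}
The $B_r(A)$ are pairwise non-isomorphic. A unital algebra which is Morita equivalent to $B_r(A)$ has the form $p\M_n(B_r(A))p$ for a projection $p$. There are only countably many equivalence classes of such projections, so each Morita class contains at most countably many of our algebras.

Suppose that $B_s(\Z)\cong p\M_n(B_r(\Z))p$. Then $[p]$ is the positive generator of $\K_0(B_r(\Z))\cong\mathbb{Z}$, so $[p]=[1]$. Stable rank one makes $p$ equivalent to $1$, whence $r=s$. The last assertion follows from Proposition \ref{ell} and the faithfulness of the trace.
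\end{proof}

The C$^*$-algebra of a minimal diffeomorphism of a closed manifold of positive dimension is finite classifiable \cite{TW}. So the corollary applies to all of the dynamical algebras studied in \cite{To4}.

\subsection{Homotopy invariant functors}

\begin{cor}
Let $H$ be a homotopy invariant functor on unital C$^*$-algebras which preserves sequential inductive limits. Then $H(B_r(A))\cong H(A)$.
\end{cor}

\begin{proof}
The maps $H(q_j)$ are isomorphisms, and they intertwine the two inductive systems.
\end{proof}

Thus total $\K$-theory, the Murray--von Neumann semigroup and the homotopy groups of the unitary group all agree for $A$ and $B_r(A)$.

\subsection{Real rank}

\begin{cor}
Every $B_r(A)$ has real rank one, and its projections are compared by traces.
\end{cor}

\begin{proof}
Write $B=B_r(A)$. Suppose that $p$ and $q$ are projections over $B$ with $\tau(p)<\tau(q)$ for all $\tau\in\T(B)$. Then $[q]-[p]$ is positive, because the corresponding statement is true for $A$ \cite{Ro2}. By stable rank one, $p\precsim q$.

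Stable rank one also implies that the real rank is at most one \cite{BP}. Suppose that it is zero, and let $d_\tau(a)<d_\tau(b)$ for all $\tau$. Hereditary subalgebras of matrix algebras over $B$ then have approximate units of projections. Given $\epsilon>0$, we can therefore find a projection $p$ with $(a-\epsilon)_+\precsim p\precsim a$. We can also find projections $q_n\precsim b$ such that $\tau(q_n)$ increases to $d_\tau(b)$ for every $\tau$. By compactness of $\T(B)$, some $q_n$ satisfies $\tau(p)<\tau(q_n)$ for all $\tau$. Thus $(a-\epsilon)_+\precsim b$ for every $\epsilon$, and $a\precsim b$. This contradicts $\rc(B)>0$.
\end{proof}

In particular, the $\K$-theory and trace of the CAR algebra do not force real rank zero for a simple nuclear algebra of stable rank one. The argument also shows that real rank zero cannot be added to the conclusion of Theorem \ref{main}.

\subsection{Tensor factorisations}

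\begin{cor}
Let $A$ be finite classifiable and let $0<r,s<\infty$. Then
\[
B_r(A)\otimes B_s(\Z)\cong A .
\]
In particular, $B_r(\Z)\otimes B_r(\Z)\cong\Z$.
\end{cor}

\begin{proof}
The tensor product is a simple limit of the tensor products of the $j$-th stages of the two systems. These are cellular. In each factor the least matrix size tends to infinity. By (\ref{dimX}), the ratio of the dimension of a disc to its matrix size stays bounded. For a product of discs of dimensions $e,e'$ and matrix sizes $n,n'$, the ratio is
\[
\frac{e+e'}{nn'}=\frac{e}{n}\cdot\frac1{n'}+\frac{e'}{n'}\cdot\frac1{n},
\]
and this tends to zero uniformly. The tensor product thus has slow dimension growth, so it is $\Z$-stable \cite{To5,Wi}. The factor $B_s(\Z)$ has a unique trace and the unital $\K$-theory of $\C$. By the K\"unneth formula, the tensor product has the same $\K$-groups, unit, traces and pairing as $A$. The classification theorem \cite{CGSTW} completes the proof.
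\end{proof}

\end{document}
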